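# The sharp proportional Dvoretzky–Rogers factorization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every $n$-dimensional normed space contains $m\ge(1-\varepsilon)n$ vectors satisfying
$$\max_i|a_i|\le\Big\|\sum_i a_ix_i\Big\|\le C\varepsilon^{-1/2}\Big(\sum_i a_i^2\Big)^{1/2},$$
and that the order $\varepsilon^{-1/2}$ is optimal. This determines the dependence on $\varepsilon$ in the factorization theorem of Bourgain and Szarek, previously known to lie between $\varepsilon^{-1/10}$ and $\varepsilon^{-1}$. For convex bodies without symmetry, we show that the optimal order is $\varepsilon^{-1}$; the previous upper bound was $\varepsilon^{-3}$.

## 1. Introduction

All spaces are real, and $c,C>0$ are absolute constants that may change from line to line. We write $|\cdot|$ for the Euclidean norm and $B_p^m$ for the unit ball of $\ell_p^m$. The singular values of a matrix are $s_1\ge s_2\ge\cdots$, extended by zeros.

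### The problem and previous results

For $0<\varepsilon<1$, let $\mathrm{DR}(\varepsilon)$ be the least $R$ with the following property. Every normed space $X$, of any finite dimension $n$, contains $m=\lceil(1-\varepsilon)n\rceil$ vectors such that
$$
\max_{i\le m}|a_i|\le\Big\|\sum_{i\le m}a_ix_i\Big\|\le R\,|a|\qquad(a\in\mathbb R^m).\tag{1}
$$
Equivalently, the identity $\ell_2^m\to\ell_\infty^m$ factors through $X$ with constant $R$.

Bourgain and Szarek [3] proved in 1988 that $\mathrm{DR}(\varepsilon)$ is finite. Szarek and Talagrand [18] obtained the bound $C\varepsilon^{-2}$. Giannopoulos improved it to $C\varepsilon^{-3/2}$ [8] and then to $C\varepsilon^{-1}$ [9]. Youssef [19] gave another proof of the last bound with a better numerical constant. A construction of Szarek [16] shows that the exponent cannot be smaller than $1/10$. Finding the right dependence on $\varepsilon$ is recorded as an open problem in [19, §3].

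The problem has a geometric form that needs no symmetry. For a convex body $K\subset\mathbb R^n$ and $p\in\{1,2\}$, put
$$
R_p(K,m)=\inf\{R:\ B_1^m\subset TK\subset RB_p^m\text{ for some affine }T:\mathbb R^n\to\mathbb R^m\}.
$$
Then $R_1(K,m)\le\sqrt m\,R_2(K,m)$. If $K=-K$, we may take $T$ linear, by passing to $(TK-TK)/2$.

The image of $B_{X^*}$ under $f\mapsto(f(x_i))_{i\le m}$ has support function $a\mapsto\|\sum a_ix_i\|$. Hence the best constant in (1) is $R_2(B_{X^*},m)$.

Let $\mathrm{DR}_{\rm ns}(\varepsilon)$ be the supremum of $R_2(K,\lceil(1-\varepsilon)n\rceil)$ over all $n$ and all convex bodies $K\subset\mathbb R^n$. Litvak and Tomczak-Jaegermann [14] proved a nonsymmetric factorization with constant $C\varepsilon^{-4}$, and Youssef [19] improved this to $C\varepsilon^{-3}$.

The full-dimensional distance $R_1(K,n)$ has recently been determined up to logarithms for the worst symmetric body. Friedland, Naor and Youssef [7] proved the upper bound $Cn^{2/3}$, and Friedland [6] proved the lower bound $cn^{2/3}/(\log n)^{5/6}$. Those estimates depend on the dimension and do not determine $\mathrm{DR}(\varepsilon)$.

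### New results

**Theorem 1.** For all $0<\varepsilon<1$,
$$
\frac c{\sqrt\varepsilon}\le \mathrm{DR}(\varepsilon)\le\frac C{\sqrt\varepsilon},
\qquad
\frac c\varepsilon\le \mathrm{DR}_{\rm ns}(\varepsilon)\le\frac C\varepsilon .
$$

This follows from a more precise statement.

**Theorem 2.** Let $0\le k<n$ be integers.

(a) Every convex body $K\subset\mathbb R^n$ satisfies $R_2(K,n-k)\le Cn/(k+1)$. If $K=-K$, then $R_2(K,n-k)\le C\sqrt{n/(k+1)}$.

(b) If $n^{9/10}\le k\le n/2$, there are convex bodies $K_{\rm s}=-K_{\rm s}$ and $K_{\rm ns}$ in $\mathbb R^n$ with
$$
R_1(K_{\rm s},n-k)\ge c\sqrt n\,\sqrt{\frac nk},\qquad
R_1(K_{\rm ns},n-k)\ge c\sqrt n\,\frac nk .
$$

To deduce Theorem 1, take $k=\lfloor\varepsilon n\rfloor$, with $n$ large for the lower bounds. For $\varepsilon>1/2$, the lower bounds follow from $R_2\ge1$.

By duality, every $n$-dimensional normed space has a subspace of codimension $k$ within Banach–Mazur distance $Cn/\sqrt{k+1}$ of $\ell_\infty^{n-k}$. This order is also optimal in the range of (b). We have not optimized that range, but [7] shows that some restriction on $k$ is necessary.

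The upper bounds come from a result about recovering a vector from a few coordinates. Say that $K\subset\mathbb R^n$ has **bounded minors** if every square minor of every matrix with columns in $K$ has absolute value at most $1$.

**Theorem 3.** Let $K\subset\mathbb R^n$ be a nonempty compact set with bounded minors, and let $0\le k<n$. There are a set $S$ of at most $k$ coordinates and a linear map $\Lambda:\mathbb R^n\to\mathbb R^n$, depending only on the coordinates in $S$, such that
$$
|x-\Lambda x|\le C\sqrt{\frac n{k+1}}\qquad(x\in K).
$$

### Method and credit

Our choice of basis resembles the selection rule of Bay and Croix [2]. They decompose a Gaussian measure on a Banach space by repeatedly choosing the norm-one functional of largest conditional variance. Maximality over the dual ball then controls the residual uniformly.

The product of successive conditional variances is a Gram determinant, so the choices can also be made simultaneously. Take $v_1,\dots,v_n\in B_{X^*}$ of maximal determinant, as in Auerbach's lemma. For any nondegenerate Gaussian measure on $X$, each $v_i$ obeys the Bay–Croix rule given the other $n-1$. More generally, any $j$ of them maximize the determinant of the conditional covariance given the other $n-j$. In the basis $(v_i)$, this says exactly that $B_{X^*}$ has bounded minors. We use this property for all $j$, in place of the John position used in earlier proofs.

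Bounded minors give eigenvalue decay under every reweighting of the coordinates. We turn this decay into a factorization with a logarithmic loss, following an idea of Matoušek, Nikolov and Talwar [15]. We then discard coordinates in stages by the method of Batson, Spielman and Srivastava [1]. The factorization is recomputed at each stage, which makes the logarithmic losses summable. Combining sparsification with weighted least squares comes from sampling recovery [5, 13].

The lower bounds use the random-polytope method of Gluskin [10] and Szarek [16].

## 2. Proof of Theorem 3

For a compact set $E$, write $\mathcal C(E)=\operatorname{conv}\{xx^{\mathsf T}:x\in E\}$. For a weight $w\in[0,\infty)^n$, write
$$W=\operatorname{diag}(w),\qquad \|x\|_w^2=\sum_iw_ix_i^2.$$
Throughout this section, $K$ is as in Theorem 3.

### 2.1. Eigenvalue decay and an approximating subspace

**Lemma 4.** For $\Sigma\in\mathcal C(K)$, the $j$-th largest eigenvalue $\lambda_j$ of $W^{1/2}\Sigma W^{1/2}$ is at most $e^2\|w\|_1/j^2$.

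*Proof.* Write $\Sigma=\sum_ap_ax_ax_a^{\mathsf T}$, with $x_a\in K$ and $p$ a probability vector. By Cauchy–Binet, every principal $j\times j$ minor of $\Sigma$ is at most
$$\sum_{\#A=j}\ \prod_{a\in A}p_a\le\frac1{j!}.$$
The $j$-th elementary symmetric function of the eigenvalues is the sum of the principal $j\times j$ minors. Therefore
$$
\lambda_j^j\le\sum_{\#J=j}\Big(\prod_{i\in J}w_i\Big)\det\Sigma_{J,J}\le\frac{\|w\|_1^j}{(j!)^2}.
$$
Now use $j!\ge(j/e)^j$. ∎

**Lemma 5.** For each integer $1\le r\le n$, there is a subspace $Y$ of dimension at most $r$, containing $\mathbf 1=(1,\dots,1)$, such that $\operatorname{dist}(x,Y)^2\le30n/r$ for all $x\in K$.

*Proof.* We use the first-variation argument of Kiefer and Wolfowitz [12]. Set $\tau=e^2n/r^2$, and let $\Sigma$ maximize $\det(\tau I+\Sigma)$ over $\mathcal C(K)$. By Lemma 4, its eigenvalues satisfy $\lambda_j\le\tau r^2/j^2$. For $x\in K$, differentiation in the direction $xx^{\mathsf T}-\Sigma$ gives
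$$
x^{\mathsf T}(\tau I+\Sigma)^{-1}x\le\sum_j\frac{\lambda_j}{\tau+\lambda_j}\le r+\sum_{j>r}\frac{r^2}{j^2}\le2r.
$$
Let $Y$ be spanned by $\mathbf1$ and the first $r-1$ eigenvectors. All remaining eigenvalues are at most $\tau$. Thus $\operatorname{dist}(x,Y)^2\le2\tau\cdot2r\le30n/r$. ∎

Fix such $r$ and $Y$. Let $\Pi$ be the orthogonal projection onto $Y$, and put
$$
Z=(I-\Pi)K\cup\{r^{-1/2}\mathbf 1\},
$$
$$
a(w)=\min_{y\in Y,\ |y|=1}\|y\|_w^2,\qquad b(w)=\max_{z\in Z}\|z\|_w^2 .
$$
Then
$$
a(\mathbf1)=1,\qquad b(\mathbf1)\le\frac{30n}r,\qquad \|w\|_1\le r\,b(w).\tag{2}
$$
We will find a weight supported on at most $16r$ coordinates with $b(w)/a(w)\le Cn/r$.

### 2.2. A factorization for every weight

**Lemma 6.** Suppose $w\ne0$ has support $S$ of size at most $N$, where $N\ge r$. There are vectors $g_i$ ($i\in S$) and $u_z$ ($z\in Z$) in $\mathbb R^S$ such that
$$
\sqrt{w_i}\,z_i=\langle g_i,u_z\rangle,\qquad |u_z|\le1,\qquad
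\sum_i|g_i|^2\le9r\,b(w)\Big(1+\log\frac Nr\Big)^2 .
$$

*Proof.* Write $b=b(w)>0$, and regard $W^{1/2}Z$ as a subset of $\mathbb R^S$. Any $M\in\mathcal C(W^{1/2}Z)$ equals $FF^{\mathsf T}$, where $F$ has columns $\sqrt{p_a}\,W^{1/2}z_a$ for a probability vector $p$ and points $z_a\in Z$. In particular, $\|F\|_{\rm HS}^2\le b$.

Each $z_a$ lies in $x_a+Y$ for some $x_a\in K\cup\{0\}$. So $F$ differs from the matrix with columns $\sqrt{p_a}\,W^{1/2}x_a$ by a matrix of rank at most $r$. The set $K\cup\{0\}$ has bounded minors, so Lemma 4 and (2) give
$$s_{r+j}(F)\le e\sqrt{rb}/j.$$
Bounding the first $2r$ singular values by Cauchy–Schwarz, we obtain
$$
\operatorname{tr}M^{1/2}\le\sqrt{2rb}+e\sqrt{rb}\sum_{r<j\le N}\frac1j
\le\sqrt{rb}\,\Big(\sqrt2+e\log\frac Nr\Big).
$$
Consequently, for sufficiently small $\delta>0$,
$$
\gamma:=\max_{M\in\mathcal C(W^{1/2}Z)}\operatorname{tr}(M+\delta I)^{1/2}\le3\sqrt{rb}\,\Big(1+\log\frac Nr\Big).
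$$

Let $M$ be a maximizer and put $H=M+\delta I$. For $\zeta\in W^{1/2}Z$, differentiation in the direction $\zeta\zeta^{\mathsf T}-M$ gives
$$\zeta^{\mathsf T}H^{-1/2}\zeta\le\operatorname{tr}(MH^{-1/2})\le\gamma.$$
Take $g_i=\gamma^{1/2}H^{1/4}e_i$ and $u_z=\gamma^{-1/2}H^{-1/4}W^{1/2}z$. These have the required inner products, $|u_z|\le1$, and $\sum_i|g_i|^2=\gamma^2$. ∎

### 2.3. Sparsification

The next lemma is a form of the barrier argument of [1] whose upper estimate is independent of the dimension. Estimates of this type appear in [4]. We include a proof.

**Lemma 7.** Let $(y_i)$ and $(g_i)$ be finite families of vectors with the same index set. Suppose $\sum_iy_iy_i^{\mathsf T}=I_d$ with $d\ge1$, and $J=\sum_ig_ig_i^{\mathsf T}\ne0$. For $0<\eta<1$ and an integer $q\ge1$, there are $t_i\ge0$, at most $q$ of them nonzero, such that
$$
\sum_it_iy_iy_i^{\mathsf T}\succeq\Big(\frac1{1+\eta}-\frac d{\eta q}\Big)I,\qquad
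\sum_it_ig_ig_i^{\mathsf T}\preceq\frac J{1-\eta}+\frac{\operatorname{tr}J}{\eta q}I .
$$

*Proof.* Put $\alpha=1/(1+\eta)$ and $\beta=1/(1-\eta)$. Call a pair $(L,U)$ *admissible* if both matrices are positive definite, $\operatorname{tr}L^{-1}\le\eta$, and $\operatorname{tr}(JU^{-1})\le\eta$. We claim that for every admissible pair there are $i$ and $t>0$ for which
$$
(L-\alpha I+ty_iy_i^{\mathsf T},\ \ U+\beta J-tg_ig_i^{\mathsf T})\tag{3}
$$
is admissible.

Set $L_1=L-\alpha I$ and $U_1=U+\beta J$. Both are positive definite, since $L\succeq\eta^{-1}I$. Define the positive numbers
$$\Delta_L=\operatorname{tr}L_1^{-1}-\operatorname{tr}L^{-1},\qquad \Delta_U=\operatorname{tr}(JU^{-1})-\operatorname{tr}(JU_1^{-1}),$$
and put
$$
\ell_i=\frac{y_i^{\mathsf T}L_1^{-2}y_i}{\Delta_L}-y_i^{\mathsf T}L_1^{-1}y_i,\qquad
u_i=\frac{g_i^{\mathsf T}U_1^{-1}JU_1^{-1}g_i}{\Delta_U}+g_i^{\mathsf T}U_1^{-1}g_i\ge0 .
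$$
By the Sherman–Morrison formula, (3) is admissible whenever $u_i<1/t<\ell_i$. It therefore suffices to show that $\sum u_i<1\le\sum\ell_i$.

Convexity of $s\mapsto\operatorname{tr}(J(U+sJ)^{-1})$ gives $\Delta_U\ge\beta\operatorname{tr}((JU_1^{-1})^2)$. Hence
$$\sum_iu_i\le\frac1\beta+\operatorname{tr}(JU_1^{-1})<1.$$

Let $\lambda_j$ be the eigenvalues of $L$, and put $\mu_j=\lambda_j-\alpha$ and $\sigma=\sum_j(\lambda_j\mu_j)^{-1}$. Then $\Delta_L=\alpha\sigma$. By Cauchy–Schwarz,
$$
\operatorname{tr}L_1^{-2}=\sigma+\alpha\sum_j\frac1{\lambda_j\mu_j^2}\ge\sigma+\frac{\alpha\sigma^2}\eta .
$$
Thus $\sum_i\ell_i\ge1/\alpha+\sigma/\eta-(\eta+\alpha\sigma)\ge1$, which proves the claim.

Start from $L=(d/\eta)I$ and $U=(\operatorname{tr}J/\eta)I$, and apply the claim $q$ times. Divide the accumulated weights by $q$. Positivity of the two final matrices gives the two inequalities. ∎

### 2.4. Iteration

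Let $j\ge2$. Suppose that $a(w)>0$ and that $w$ has at most $4^{j+1}r$ nonzero entries.

Choose a basis $f_1,\dots,f_d$ of $Y$ that is orthonormal for $\|\cdot\|_w$. For $i$ in the support of $w$, put
$$y_i=\sqrt{w_i}\,(f_1(i),\dots,f_d(i)).$$
Then $\sum y_iy_i^{\mathsf T}=I_d$ and $d\le r$. Take $g_i$ from Lemma 6 with $N=4^{j+1}r$. Apply Lemma 7 with $q=4^jr$ and $\eta=2^{-j}$, and set $w_i'=t_iw_i$.

The weight $w'$ has at most $4^jr$ nonzero entries. Since $r/(\eta q)=\eta$, the first inequality of Lemma 7 gives
$$a(w')\ge(1-2\eta)\,a(w)>0.$$
Evaluating the second inequality at $u_z$ gives, for every $z\in Z$,
$$
\|z\|_{w'}^2\le\frac{\|z\|_w^2}{1-\eta}+9\eta\,b(w)\big(1+(j+1)\log4\big)^2 .
$$
It follows that
$$
\frac{b(w')}{a(w')}\le(1+Cj^22^{-j})\,\frac{b(w)}{a(w)} .
$$

Start with $w=\mathbf1$ and any $j\ge2$ such that $4^{j+1}r\ge n$. Repeat this step for $j,j-1,\dots,2$. The product $\prod_{j\ge2}(1+Cj^22^{-j})$ converges. By (2), the final weight $w$ has a support $S$ with
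$$
\#S\le16r,\qquad \frac{b(w)}{a(w)}\le\frac{Cn}r .
$$

Let $\Lambda x$ be the unique minimizer of $\|x-y\|_w$ over $y\in Y$. The map $\Lambda$ is linear, depends only on the coordinates in $S$, fixes $Y$, and does not increase $\|\cdot\|_w$. For $x\in K$ and $z=(I-\Pi)x$, we get
$$
|x-\Lambda x|^2=|z-\Lambda z|^2=|z|^2+|\Lambda z|^2\le\frac{30n}r+\frac{b(w)}{a(w)}\le\frac{Cn}r .
$$

If $k\ge16$, take $r=\lfloor k/16\rfloor$. If $k<16$, take $S=\varnothing$ and $\Lambda=0$; this suffices because $K\subset[-1,1]^n$. Theorem 3 is proved. ∎

## 3. The upper bounds: proof of Theorem 2(a)

Let $K$ be a convex body. Choose $v_1,\dots,v_n\in K$ maximizing $|\det(v_1,\dots,v_n)|$, and apply a linear isomorphism so that $v_i=e_i$.

Given $x_1,\dots,x_j\in K$ and a set $J$ of $j$ rows, the corresponding minor is
$$\pm\det\big(x_1,\dots,x_j,(e_i)_{i\notin J}\big).$$
By maximality, $K$ has bounded minors.

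Take $S$ and $\Lambda$ from Theorem 3. Choose a set $I$ of $n-k$ indices disjoint from $S$, and let $Tx$ be the restriction of $x-\Lambda x$ to $I$. Since $\Lambda e_i=0$ for $i\in I$,
$$
\{e_i:i\in I\}\subset TK\subset C\sqrt{\frac n{k+1}}\;B_2^{I}.\tag{4}
$$
If $K=-K$, then $TK\supset B_1^I$. This proves the symmetric assertion.

For general $K$ and $k=0$, John's theorem gives an affine image of $K$ between $B_2^n$ and $nB_2^n$.

For $k\ge1$, we factor out block sums, as in [14], and use a cosine basis within each block. Apply (4) with $\lfloor k/2\rfloor$ in place of $k$. By convexity, $TK$ contains every probability vector on $I$. Partition $I$ into $\lceil k/2\rceil$ nonempty blocks, each of size at most $3n/k$.

On a block of size $b$, consider
$$
h_l(i)=\cos\frac{\pi l(2i-1)}{2b}\qquad(1\le l<b,\ 1\le i\le b).
$$
These vectors are orthogonal to each other and to $\mathbf1$. They satisfy $|h_l|^2=b/2$ and $\|h_l\|_\infty\le1$. The $(b-1)\times b$ matrix with rows $2h_l$ therefore has norm at most $\sqrt{2b}$. It sends the probability vectors $(\mathbf1\pm h_l)/b$ to $\pm e_l$.

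Let $H$ be the direct sum of these matrices. It has $n-k$ rows and norm at most $\sqrt{6n/k}$. Hence
$$
B_1^{n-k}\subset HTK\subset\frac{Cn}{k+1}B_2^{n-k}.\qquad∎
$$

## 4. The lower bounds: proof of Theorem 2(b)

Put $m=n-k$ and $\varepsilon=k/n$, so that $\varepsilon\ge n^{-1/10}$. The Euclidean ball has $R_1(B_2^n,m)=\sqrt m$, which settles the cases where $n$ is bounded or $\varepsilon>1/200$. We may thus assume that $n$ is large and $\varepsilon\le1/200$.

We use two known facts about matrices with independent standard Gaussian entries.

**(G1)** (Szarek [16, 17].) If $G$ is $\ell\times\ell$ and $2\le d\le\ell/2$, then with probability at least $1-Ce^{-cd^2}$,
$$c\,d/\sqrt\ell\le s_{\ell+1-d}(G)\le C\,d/\sqrt\ell.$$

**(G2)** If $G$ is $n\times4n$, then with probability at least $1-2e^{-cn}$,
$$\|G\|\le4\sqrt n,\qquad \|G^{\mathsf T}x\|_1\ge n|x|\quad\text{for all }x.$$

The second fact follows from Gaussian concentration and Gordon's inequalities [11], which give $\mathbb E\|G\|\le3\sqrt n$ and
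$$\mathbb E\min_{|x|=1}\|G^{\mathsf T}x\|_1\ge\big(4\sqrt{2/\pi}-2\big)n>1.1\,n.$$

We also use the inequality $s_{i+j-1}(A+B)\le s_i(A)+s_j(B)$ repeatedly.

### 4.1. A uniform singular value estimate

Let $\mathcal A$ be the set of $4n\times m$ matrices $A$ with $\sum_{j,i}|A_{ji}|\le n$.

**Lemma 8.** There is an $n\times4n$ matrix $\Gamma$ with the following properties.

1. $\|\Gamma^{\mathsf T}x\|_1\ge\sqrt n\,|x|$ for all $x\in\mathbb R^n$.
2. $s_{m+1-k}(\Gamma A)\le C\varepsilon\,s_{\lceil n/3\rceil}(A)+C\varepsilon^3$ for all $A\in\mathcal A$.
3. If $A\in\mathcal A$ and $\operatorname{rank}(\Gamma A)\le2k$, then $s_{7k}(A)\le C\varepsilon^{5/2}$.

*Proof.* Let $\Gamma=G/\sqrt n$, with $G$ standard Gaussian.

*A fixed matrix.* Fix $A'\in\mathcal A$ with singular values $\sigma_1\ge\dots\ge\sigma_m$. By rotation invariance, the singular values of $GA'$ are distributed as those of $G'\operatorname{diag}(\sigma_i)$, where $G'$ is a standard Gaussian $n\times m$ matrix.

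Put $p=\lfloor n/2\rfloor$. Project the columns of $G'\operatorname{diag}(\sigma_i)$ onto the orthogonal complement of the first $p$ columns of $G'$. This changes the matrix by rank at most $p$ and annihilates its first $p$ columns. The other columns form $G''\operatorname{diag}(\sigma_{p+1},\dots,\sigma_m)$, where $G''$ is standard Gaussian of size $(n-p)\times(m-p)$. Extend $G''$ to a square Gaussian matrix and apply (G1) with $d=3k$. This gives
$$
s_{n+1-3k}(\Gamma A')\le C\varepsilon\,s_{p+1}(A').\tag{5}
$$
Applying (G1) with $d=3k$ to the upper left $6k\times6k$ block of $G'$ gives
$$
s_{3k+1}(\Gamma A')\ge c\sqrt\varepsilon\,s_{6k}(A').\tag{6}
$$
Both estimates hold with probability at least $1-Ce^{-ck^2}$.

*A net.* Let $h=\varepsilon^7$, and let $\mathcal N$ consist of the members of $\mathcal A$ with entries in $h\mathbb Z$. Each is a sum of $\lfloor n/h\rfloor$ terms, each term being zero or $\pm h$ times a matrix unit. Therefore
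$$
\log\#\mathcal N\le\frac nh\log(9n^2)\le n^{17/10}\log(9n^2).
$$
Since $k^2\ge n^{18/10}$, we can fix $G$ satisfying (G2) for which (5) and (6) hold for all $A'\in\mathcal N$. In particular, property 1 holds and $\|\Gamma\|\le4$.

*Approximation.* Given $A\in\mathcal A$, round its entries toward zero to obtain $A'\in\mathcal N$. Then $\|A-A'\|_{\rm HS}^2\le hn$, so
$$
s_{k+1}(A-A')\le\varepsilon^3,\qquad s_{k+1}(\Gamma A-\Gamma A')\le4\varepsilon^3 .
$$
By (5),
$$
s_{n+1-2k}(\Gamma A)\le C\varepsilon\big(s_{p+1-k}(A)+\varepsilon^3\big)+4\varepsilon^3 .
$$
This is property 2, because $n+1-2k=m+1-k$ and $p+1-k\ge\lceil n/3\rceil$.

If $\operatorname{rank}(\Gamma A)\le2k$, then $s_{3k+1}(\Gamma A')\le4\varepsilon^3$. By (6),
$$s_{7k}(A)\le s_{6k}(A')+\varepsilon^3\le C\varepsilon^{5/2}.\qquad∎$$

### 4.2. The two bodies

Let $\gamma_1,\dots,\gamma_{4n}$ be the columns of $\Gamma$. They span $\mathbb R^n$ by property 1. Define
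$$
K_{\rm s}=\operatorname{conv}\{\pm\gamma_j\},\qquad K_{\rm ns}=\operatorname{conv}\{0,\gamma_1,\dots,\gamma_{4n}\}.
$$
Let $K$ be either body, and suppose $B_1^m\subset TK\subset RB_1^m$ for an affine map $T$. Let $B$ be the linear part of $T$, with rows $b_1,\dots,b_m$.

Since $0\in K$, we have $\|B\gamma_j\|_1\le2R$. Property 1 gives
$$
\sqrt n\sum_i|b_i|\le\sum_i\|\Gamma^{\mathsf T}b_i\|_1=\sum_j\|B\gamma_j\|_1\le8nR .
$$
Thus $\beta:=n^{-1}\sum_i|b_i|$ satisfies $\beta\le8R/\sqrt n$.

Choose $a_i^\pm\in B_1^{4n}$ with $T(\Gamma a_i^\pm)=\pm e_i$. When $K=K_{\rm ns}$, choose them with nonnegative entries. Let $D$ have columns $(a_i^+-a_i^-)/2$. Then $B\Gamma D=I_m$, so every $b_i$ is nonzero. Put
$$
\omega_i=\sqrt{|b_i|/\beta},\qquad\Omega=\operatorname{diag}(\omega_i),\qquad A=D\Omega .
$$
Since $\sum\omega_i^2=n$ and the columns of $D$ lie in $B_1^{4n}$, we have $A\in\mathcal A$ and $\|A\|_{\rm HS}^2\le n$.

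The matrix $\Omega^{-1}B$ is a left inverse of $\Gamma A$. Among left inverses, the pseudoinverse has the least Hilbert–Schmidt norm. Hence
$$
n\beta^2=\|\Omega^{-1}B\|_{\rm HS}^2\ge\sum_{j\le m}s_j(\Gamma A)^{-2}\ge k\,s_{m+1-k}(\Gamma A)^{-2}.
$$
Together with property 2, this gives
$$
R\ge\frac{c\sqrt{n/\varepsilon}}{s_{\lceil n/3\rceil}(A)+\varepsilon^2}.\tag{7}
$$

The bound $\|A\|_{\rm HS}^2\le n$ implies $s_{\lceil n/3\rceil}(A)\le\sqrt3$. So $R\ge c\sqrt{n/\varepsilon}$, which proves the assertion for $K_{\rm s}$.

### 4.3. The extra factor without symmetry

Now let $K=K_{\rm ns}$. By (7), it remains to prove that $s_{\lceil n/3\rceil}(A)\le C\sqrt\varepsilon$.

Let $P$ have columns $(a_i^++a_i^-)/2$. Its entries are nonnegative, its column sums are at most $1$, and $|D_{ji}|\le P_{ji}$. In particular, $P\in\mathcal A$.

The columns of $\Gamma P$ lie in $T^{-1}(0)$, an affine subspace of dimension $k$. Thus $\operatorname{rank}(\Gamma P)\le k+1\le2k$. Property 3 gives
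$$s_r(P)\le C\varepsilon^{5/2},\qquad r:=7k.$$

Put $\ell=\lceil n/10\rceil$, so that $\ell\ge2r$. Let $M$ be any $\ell\times\ell$ submatrix of $P$, with its rows and columns in any order. List its complex eigenvalues so that $|\mu_1|\ge\dots\ge|\mu_\ell|$. The bound on column sums gives $|\mu_1|\le1$ and $\|M\|_{\rm HS}^2\le n$.

Apply Weyl's product inequality, and bound the first $r$ singular values by the arithmetic–geometric mean inequality:
$$
|\mu_{2r}|^{2r}\le\prod_{j\le2r}s_j(M)\le(n/r)^{r/2}\,(C\varepsilon^{5/2})^r\le(C\varepsilon^2)^r .
$$
Consequently
$$
\operatorname{tr}M\le2r+C\varepsilon\ell\le\theta\ell,
$$
where $\theta=C_0\varepsilon$ for an absolute constant $C_0$.

It follows that $P$ cannot have $\ell$ entries larger than $\theta$ in distinct rows and distinct columns. Take a maximal family of such entries. It has fewer than $n/10$ members, and its rows and columns cover every entry of $P$ larger than $\theta$.

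Replace those rows and columns of $A$ by zeros, and call the result $A_0$. Then
$$
\operatorname{rank}(A-A_0)\le\frac n5,\qquad
\|A_0\|_{\rm HS}^2\le\sum_i\omega_i^2\,\theta\sum_jP_{ji}\le\theta n .
$$
Therefore
$$
s_{\lceil n/3\rceil}(A)^2\le\frac{\theta n}{n/3-n/5}\le C\varepsilon .
$$
Substituting in (7) gives $R\ge c\sqrt n/\varepsilon$. This completes the proof of Theorem 2, and hence of Theorem 1. ∎
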